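# Computing the crossing number of a knot is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is NP-hard to compute the crossing number of a knot in the 3-sphere, and coNP-hard to decide whether a knot diagram has the fewest possible crossings. Both statements hold for hyperbolic knots. The main step is to show that, when the crossing number of a knot is close to the absolute value of its signature, a long twist in one efficient diagram can be found in every other one.

## §0. Introduction

The *crossing number* $c(K)$ of a knot $K\subset S^3$ is the least number of crossings in a diagram of $K$. Like the *canonical genus*, the least genus produced by Seifert's algorithm, it is a minimum over all diagrams. Upper bounds come from pictures, and lower bounds are scarce. Some diagrams can be recognized as minimal at a glance, the reduced alternating ones being the best known [Ka], [Mu], [Th]. It is natural to ask whether some efficient test works for all diagrams.

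For the genus, deciding whether $g(K)\le k$ lies in both NP [AHT] and coNP [L3], so that problem is not expected to be NP-hard. For each fixed $k$, deciding whether $c(K)\le k$ lies in NP [L4]. In the other direction, de Mesmay, Schaefer and Sedgwick [MSS] proved that the crossing number of *links*, with arbitrarily many components, is NP-hard. They left the case of knots open, and to our knowledge it has remained so. Their lower bounds come from linking numbers, which a knot does not have. Other methods for knots lose a constant factor [L2], or give only a growth rate along a twist family [BM].

**Theorem 1.** *Given a knot diagram $D$ and an integer $k$, it is NP-hard to decide whether the knot has crossing number at most $k$. It is coNP-hard to decide whether $D$ is a minimal diagram. Both statements remain true for diagrams of hyperbolic knots.*

Our starting point is an idea of Brittenham [Br]. He showed that a bound on canonical genus confines the crossings of a diagram to boundedly many rows. The knot is then obtained by twisting along circles that surround those rows, and this bounds its volume. That argument goes from a diagram to geometry. We need to make the return trip, from geometry to an unknown diagram.

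Call a row of positive crossings a *twist* if consecutive crossings bound bigons and the two strands point the same way along the row. Its *crossing circle* is the small loop around the two strands. We write $\sigma$ for the signature, normalized to be negative on positive knots.

**Theorem 2.** *There is an absolute constant $A$ with the following property. Let $K$ be a hyperbolic knot, let $X\ge1$, and let $D,D'$ be diagrams of $K$, each with at most $-\sigma(K)+X$ crossings. Let $C$ be a union of crossing circles of twists of $D$, each twist having at least $AX^{20}$ crossings, and no two circles being homotopic in $S^3\setminus K$. Then $K\cup C$ is isotopic to $K\cup C'$, where $C'$ is a union of crossing circles of twists of $D'$.*

It is essential for Theorem 1 that the threshold is polynomial in $X$. We will join the components of a link by long twists to form a knot. Theorem 2 finds those twists in any minimal diagram of the knot. We can then separate the components again, and use linking numbers after all.

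## §1. The plan, and diagrams with large signature

We first show that the diagrams in Theorem 2 have few twists. In §§2–3 we show that the crossing circles of the long ones are short geodesics, and in §4 we compare two diagrams. In §5 we encode a Boolean formula in a graph, and in §6 we turn the graph into a knot. Throughout, $A$ denotes an absolute constant which may change from line to line.

Call a diagram $D$ of $K$, with $c(D)$ crossings, *$X$-twisted* if $2g(K)\ge c(D)-X$ and $D$ has a chosen family of at most $X$ disjoint twists containing all but at most $X$ crossings.

**Lemma 1.** *If $c(D)\le-\sigma(K)+X$, with $X\ge1$, then the maximal twists make $D$ an $AX^4$-twisted diagram.*

*Proof.* The genus condition holds because $2g\ge|\sigma|$. Let $D$ have $c=c(D)$ crossings, $c_+$ of them positive, and $s$ Seifert circles. Its Seifert surface $\Sigma$ has $b_1=c-s+1\ge|\sigma|$, so $s\le X+1$.

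Some set of crossing changes unknots $D$, and so does the complementary set. One of these sets contains at most $c_+/2$ positive crossings. Changing a positive crossing raises $\sigma$ by at most 2, and changing a negative one does not raise it. Hence $-\sigma\le c_+$, and $D$ has at most $X$ negative crossings.

Next, following the use of sub-surfaces in [Ba], note that a subspace of $H_1(\Sigma)$ on which the symmetrized Seifert form is non-negative has dimension at most $(b_1+\sigma)/2\le X/2$. The torus link $T(3,6j)$ has signature $-8j$ [GLM], so its standard surface, with $b_1=12j-2$, carries such a subspace of dimension $2j-1$. Suppose $r$ positive bands on one side of a Seifert circle alternate with $r$ on the other side, the bands on each side all going to a single circle. These bands and three disks form the standard surface of $T(3,r)$. Therefore $r\le AX$.

Each crossing has a *forward* corner, between its outgoing strands, and a *backward* corner. These two kinds alternate around each face of $D$. If a face has $i$ forward corners, give it the number $1-i$. The total is $(c+2)-c=2$, and at most $s$ faces have $i=0$. So at most $2s$ forward corners lie in faces with $i\ge2$.

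A face with $i=1$ is a rectangle between two Seifert circles. It is a bigon unless a band is attached to one of its sides from behind. At most $AX$ rectangles involve a negative crossing. For each ordered triple of Seifert circles, the previous paragraph allows at most $AX$ of the remaining rectangles to lie between the first two and have a band from the second to the third attached behind.

So all but $AX^4$ positive crossings are followed by a bigon leading to another positive crossing. Each maximal twist ends at one of the exceptions, unless $D$ is a $(2,c)$ torus diagram, which needs only one twist. ∎

We fix some notation for an $X$-twisted diagram. The $k$th twist has a crossing circle $C_k$, oriented so that $\mathrm{lk}(C_k,K)=2$. These circles bound disjoint disks $\Delta_k$, each meeting $K$ twice. The twist has $2n_k+1$ or $2n_k+2$ crossings. Let $T_k$ be the torus around $C_k$, with meridian $\mu_k$ and longitude $\lambda_k$. In the link exterior, $\Delta_k$ becomes a pair of pants $P_k$.

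Remove $n_k$ full twists from the $k$th twist, for every $k$. This leaves a diagram with at most $3X$ crossings, and does not change the link exterior. Seifert's algorithm gives a surface meeting each $C_k$ twice, and so a surface $F$ in the exterior of $K\cup\bigcup C_k$ with the following properties.

- $F$ has genus at most $2X$, and one boundary curve on $K$.
- $F$ has two boundary curves on each $T_k$. With suitable orientation, all of these are $\nu_k=\mu_k+n_k\lambda_k$.
- The class $[F]+\sum2n_k[P_k]$ is dual to linking number with $K$.

The last property is checked by evaluating on meridians.

## §2. Drilling out the circles

Let $J$ be a non-empty set of the chosen twists. Let $N_J$ be the exterior of $K\cup\bigcup_{j\in J}C_j$, and put $\Theta=K\cup\bigcup_{j\in J}\Delta_j$. In this section, disks and pants are those indexed by $J$.

**Lemma 2.** *Suppose that:*

*(a) every sphere meeting $K$ in two points and missing the disks bounds a ball which misses the disks and meets $K$ in an unknotted arc;*

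*(b) no annulus in $N_J$ missing the pants joins the longitudes of two different circles;*

*(c) no torus missing $\Theta$ bounds a knotted solid torus in which $K$ has winding number 2.*

*Then the JSJ tori of $N_J$ can be isotoped off the pants. Moreover, either $|J|=1$ and $N_J$ is Seifert fibered, or a single hyperbolic JSJ piece $N_0$ contains $\partial N_J$.*

*Proof.* Linking numbers show that $N_J$ is irreducible and that the pants are incompressible. Call an annulus *flat* if each of its boundary curves is a meridian of $K$ or a longitude of a circle. We claim that there is no essential flat annulus.

If there is one, choose it to meet the pants in as few curves as possible, with its boundary off them. Each intersection curve is a core of the annulus and is peripheral in the pants. An outermost such curve cuts off a collar in the pants. Cutting the annulus there and attaching two copies of the collar gives two flat annuli with fewer intersections, and one of them is essential. So our annulus $E$ misses the pants.

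If both ends of $E$ are meridians, it is boundary-parallel by (a). A meridian and a longitude have different linking numbers with $K$. By (b), then, both ends are longitudes on one $T_j$.

Together with an annulus of $T_j$ missing $P_j$, the annulus $E$ bounds a region $Y\subset N_J$ that misses the pants and $K$. The core of $E$ bounds a copy of $\Delta_j$ outside $Y$. So the complement of $Y$ is a solid torus in which $K$ has winding number 2. By (c), $Y$ is a solid torus with the core of $E$ as a longitude, and $E$ is boundary-parallel. This proves the claim.

Now make the JSJ tori meet the pants minimally. An outermost intersection curve would give an annulus from a JSJ torus to $\partial N_J$. Two copies of it, joined by going around the torus, would form an essential flat annulus. So the tori miss the pants, and one piece contains all the pants and all of $\partial N_J$.

If that piece is Seifert fibered, then $P_j$ is horizontal and meets all of its boundary tori. Then the piece is $N_J$, and $|J|=1$. Otherwise it is hyperbolic, by Thurston's theorem. ∎

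## §3. Measuring the meridians

The argument of the 6-theorem [Ag], [L1], applied to $F$, would bound the length of $\nu_j$ if every circle were drilled out. We must leave some circles filled, however, and capping $F$ with copies of their pants costs $\sum2n_k$. That loss would compound as we filled one circle after another. The next bound does not depend on the $n_k$ at all.

**Proposition 3.** *Suppose that a hyperbolic JSJ piece $N_0$ contains $\partial N_J$. For each $j\in J$ there is an integer $n\ge n_j$ such that $\mu_j+n\lambda_j$ has length at most $AX^2$ on the maximal cusp of $N_0$ at $T_j$.*

We extend the translations of the cusp to a quasimorphism, in the manner of Hull and Osin [HO], and evaluate it on $\partial F$; compare also [Ca]. A random choice in the extension makes it vanish exactly on the terms that might otherwise be large.

*Proof.* Let $\Gamma=\pi_1(N_J)$. Let $\Omega$ be the set of boundary planes of the universal cover, and $\mathcal P\subset\Omega$ the lifts of $T_j$. Call the lifts of $N_0$ *chambers*. Each is a copy of $\mathbb H^3$, with its boundary planes regarded as parabolic points at infinity. We *project* $v\in\Omega$ to a chamber by taking $v$ itself if it belongs to that chamber, and otherwise the plane of the chamber that separates it from $v$.

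Each $p\in\mathcal P$ has a horoball $H_p$ in its chamber, lifted from the maximal cusp. Choose upper half-space coordinates there, equivariantly up to translation, with $p=\infty$ and $H_p$ at height 1. Let $z_p(v)\in\mathbb C$ be the projection of $v\ne p$. Put
$$w_p(u,v)=z_p(v)-z_p(u),$$
and $w_p(u,v)=0$ if $p\in\{u,v\}$. An element $g\in\pi_1(T_j)$ translates by some $\tau(g)\in\mathbb C$, and we must bound $|\tau(\mu_j+n\lambda_j)|$.

In other coordinates on the chamber, where $H_p$ has diameter $d$ and points are identified with their projections,
$$|w_p(u,v)|=\frac{d\,|u-v|}{|u-p|\,|v-p|},\qquad |w_p(\infty,v)|=\frac d{|v-p|}.\tag{1}$$

Say that $p$ is *large* for $(u,v)$ if $|w_p(u,v)|\ge4$. Only finitely many $p$ are large for a given pair. If $p$ is large for $(\infty,0)$, then $|p|\le d/4$, and $H_p$ meets the vertical axis in an interval $[h,h']$ with
$$hh'=|p|^2,\qquad h'\ge0.9\,d,\qquad h'\ge10h.\tag{2}$$
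For different $p$ these intervals have disjoint interiors.

**Step 1: the quasimorphism.** Let $R=1000X$, and choose $\theta$ uniformly in $[0,\frac12]$. Define $\chi:\mathbb C\to\mathbb C$ by applying
$$x\mapsto \mathrm{sign}(x)\,R\,\lfloor |x|/R+\theta\rfloor$$
to real and imaginary parts. Then $\chi$ is odd, vanishes for $|w|<R/2$, and satisfies $|\chi(w)-w|\le2R$. On a given disk of radius $\epsilon\le6$, it fails to be constant with probability at most $8\epsilon/R$. Put
$$\Phi(u,v)=\sum_{p\in\mathcal P}\chi(w_p(u,v)).$$
This is antisymmetric and $\Gamma$-invariant. For $u_1,u_2,u_3\in\Omega$, let $\delta_p$ be the contribution of $p$ to $\Phi(u_1,u_2)+\Phi(u_2,u_3)+\Phi(u_3,u_1)$. We claim that
$$\mathbb E\sum_{p\ne u_1,u_2,u_3}|\delta_p|\le180R.\tag{3}$$

For such a $p$, the three values of $w_p$ sum to zero, so $|\delta_p|\le6R$. Let $m_p$ be the least of their absolute values. If $m_p\le1$, the other two are opposite up to $m_p$, and $\delta_p\ne0$ with probability at most $8m_p/R$. So $\mathbb E|\delta_p|\le6R\min(1,m_p)$. Also $\delta_p=0$ unless $p$ is large for some pair.

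Since the JSJ pieces of the cover form a tree, the three points have distinct projections in at most one chamber. Outside it, $m_p=0$. Inside it, sort the $p$ into six classes according to which pair is longest and which is shortest. For one class, take coordinates in which these pairs are $(\infty,0)$ and $(0,1)$ respectively.

By (1), $|p|\ge1$ and $|p-1|\ge1$, so $|p-1|\ge|p|/2$. By (2), $m_p\le2d/|p|^2\le3/h$ and $h'\ge1$. The lower endpoints of the intervals, after the first, are therefore at least $1,10,100,\dots$. So $\sum\min(1,m_p)\le5$ in each class, which proves (3).

Write $a\approx b$ when $\mathbb E|a-b|\le AR$. Fix a lift $v$ of the torus around $K$, and let $f(g)=\Phi(v,gv)$. By (3),
$$f(gg')\approx f(g)+f(g'),\qquad f(g)\approx\Phi(u,gu)\quad(u\notin\mathcal P).$$
The second relation comes from cutting the quadrilateral $v,gv,gu,u$ into two triangles. It shows that $f$ is conjugation invariant up to $\approx$. It also shows that $f(g)\approx0$ when $g$ is peripheral for a boundary torus other than $T_j$.

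If $g$ fixes $p\in\mathcal P$, apply (3) to $v,gv,p$. Since $\Phi(gv,p)=\Phi(v,p)$, we get $f(g)\approx\tau(g)$.

**Step 2: products of two meridians.** Let $\gamma=x_0x_1$, where $x_0,x_1$ are conjugates of a meridian of $K$, and suppose that $\gamma$ fixes no element of $\Omega$. Extend to a sequence $x_s$, $s\in\mathbb Z$, by requiring $x_sx_{s+1}=\gamma$. Let $v_s\in\Omega$ be fixed by $x_s$. Then $v_s\ne v_{s+1}$ and
$$v_{s+2}=x_{s+1}^{-1}v_s=\gamma^{-1}v_s .$$
Hence $\Phi(v_{s+1},v_{s+2})=-\Phi(v_s,v_{s+1})$. We claim that, with probability at least $1-100/R$,
$$\Phi(v_0,v_{2n})=\sum_{s=0}^{2n-1}\Phi(v_s,v_{s+1})=0\quad\text{for all }n\ge0.\tag{4}$$

There are two cases. Either all $v_s$ belong to one chamber, or $v_0$ and $v_1$ belong to different chambers. In the second case the chambers of the $v_s$ lie in order along a line in the JSJ tree, because $x_s$ fixes no plane of its chamber except $v_s$. We establish two facts.

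*(i) If $p$ is not large for any step $(v_s,v_{s+1})$, then all the $z_p(v_s)$ lie within 40 of each other.*

In the second case at most two steps are non-zero. In the first case we may assume that $p$ belongs to the common chamber. Use the coordinate $z_p$, and put $a=\gamma(\infty)$, $b=\gamma^{-1}(\infty)$. As $\gamma H_p$ and $H_p$ do not overlap, $|\gamma z-a|\,|z-b|\le1$. So one of $v_s,v_{s-2}$ is within 1 of $\{a,b\}$, and every $v_s$ is within 9 of $\{a,b\}$. The steps are shorter than 4, so (i) follows.

*(ii) For $p$ large for $(v_0,v_1)$, put $\epsilon_p=\sup_{s\ge1}|w_p(v_1,v_s)|+\sup_{s\le0}|w_p(v_s,v_0)|$. Then $\sum_p\epsilon_p\le6$.*

By symmetry, it is enough to bound the sum of the first terms by 3. Such a term vanishes unless $p$ belongs to the chamber of $v_1$. Take coordinates there in which $v_1=\infty$, $v_0$ projects to 0, and $x_1^{-1}(z)=z+1$. Each $H_p$ does not overlap its translate, so it has diameter $d\le1$.

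In the second case, all $v_s$ with $s\ge2$ project to 1. In the first case $x_0(z)=z/(\omega z+1)$ for some $\omega$. In the coordinate $1/(\omega z)$, the map $x_0$ is a unit translation and $H_p$ has diameter $d/(|\omega||p|^2)$, which must again be at most 1. If some $p$ is large, this gives $16\le d^2/|p|^2\le|\omega|$. Then
$$\gamma^{-1}(z)=1+\frac1{1/z-\omega}$$
maps $\{|z|\ge\frac12\}\cup\{\infty\}$ to within $1/14$ of 1. So all $v_s$ with $s\ge2$ lie within $1/14$ of 1.

In both cases $|p|\le\frac14$, and (1) gives $|w_p(v_1,v_s)|\le2d$. By (2), the diameters of these horoballs sum to less than $3/2$. This proves (ii).

Fact (ii) holds equally for the step $(v_1,v_2)$, and every step is a $\gamma$-translate of one of these two. So with probability at least $1-100/R$, the function $\chi$ is constant on the disk of radius $\epsilon_p$ about $w_p(v_s,v_{s+1})$ whenever $p$ is large for that step.

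On this event we check the first equality in (4) for each $p$ separately. If $p$ is never large, both sides vanish by (i). If $p$ is large for step $s$, every other step has $|w_p|\le12$. Both sides then equal $\chi(w_p(v_s,v_{s+1}))$ if $0\le s<2n$, and both vanish otherwise.

**Step 3: evaluating on $\partial F$.** The surface $F$ lies in $N_J$. So a product of conjugates of its boundary elements is a product of at most $2X$ commutators. By Step 1, the sum of $f$ over the boundary elements has expected absolute value at most $AXR$.

The curve on $K$, and the $\nu_k$ with $k\in J\setminus\{j\}$, contribute $\approx0$. Each copy of $\nu_j$ contributes $\approx\tau(\nu_j)$.

For $k\notin J$, we have $\nu_k=\gamma_k^{n_k}$ in $\Gamma$, where $\gamma_k$ represents $C_k$. The pants $P_k$ exhibit $\gamma_k$ as a product of two meridians. There are three possibilities.

- If $\gamma_k$ is conjugate into $\pi_1(T_j)$, it is conjugate to $\lambda_j$, since it links $K$ twice and $C_j$ zero times. Then $f(\nu_k)\approx n_k\tau(\lambda_j)$.
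- If $\gamma_k$ is peripheral for another boundary torus, then $f(\nu_k)\approx0$.
- Otherwise $f(\nu_k)\approx-\Phi(v_0,v_{2n_k})$, in the notation of Step 2.

Let $n$ be $n_j$ plus the sum of the $n_k$ of the first kind. Then $2\tau(\mu_j+n\lambda_j)$ differs from a sum of terms of the third kind by a random error of expected size at most $AXR$. With probability at least $1/2$, the error is at most twice that bound. With probability at least $9/10$, all terms of the third kind vanish, by (4). Some $\theta$ does both, and so $|\tau(\mu_j+n\lambda_j)|\le AX^2$. ∎

## §4. Finding the twists in a second diagram

The *normalized length* of a slope on a cusp is its length divided by the square root of the area of the cusp torus. We use the following form of the Dehn filling theorem of Hodgson and Kerckhoff [HK]; see also [FPS]. *Suppose slopes on some cusps of a hyperbolic 3-manifold have normalized lengths $L_j$, with $\epsilon=\sum L_j^{-2}\le10^{-3}$. Then the filled manifold is hyperbolic, and the cores are isotopic to a geodesic link of total length at most $10\epsilon$.*

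Fix a large absolute constant $A_1$, and call a twist of an $X$-twisted diagram *long* if $n_k\ge A_1X^2$.

**Lemma 4.** *Let $J$ be a non-empty set of long twists, with $n_j\ge n$ for all $j\in J$.*

*(1) If a hyperbolic JSJ piece $N_0$ contains $\partial N_J$, then filling $N_0$ along the $\mu_j$ gives a hyperbolic manifold. The cores form a geodesic link of total length at most $AX^3/n^2$.*

*(2) If $K$ is hyperbolic and no two of the $C_j$ are homotopic in $S^3\setminus K$, then $\bigcup_{j\in J} C_j$ is isotopic to such a geodesic link in $S^3\setminus K$.*

*Proof.* (1) Let $\nu$ be the slope given by Proposition 3, and measure lengths on the maximal cusp. There $|\lambda_j|\ge1$, and the torus has area at most $|\lambda_j||\nu|$. Also $|\mu_j|\ge n_j|\lambda_j|-|\nu|\ge n_j|\lambda_j|/2$. Hence $L_j^2\ge n_j^2/(AX^2)$, and the filling theorem applies.

(2) We check the hypotheses of Lemma 2. Conditions (b) and (c) are immediate.

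For (a), the knot $K$ is prime, so one side of the sphere meets it in an unknotted arc. If that side contained $\Delta_j$, removing $n_j$ full twists there would give a knot having $K$ as a summand. That knot has a diagram with $c(D)-2n_j<2g(K)$ crossings, so its genus is less than $g(K)$. This is impossible.

Since $K$ is hyperbolic, $N_J$ is not Seifert fibered. So $N_0$ exists, and (1) applies. Any JSJ torus bounding $N_0$ would remain essential after the filling, so $N_0=N_J$. ∎

*Proof of Theorem 2.* By Lemma 1, both diagrams are $Y$-twisted, with $Y=AX^4$. We may assume that each circle of $C$ belongs to a twist with $n_k\ge n=A_2Y^5$, where $A_2$ is as large as we like. By Lemma 4, $C$ is isotopic to a geodesic link of length at most $AY^3/n^2$ in $M=S^3\setminus K$.

In $D'$, choose one circle from each homotopy class of crossing circles of long twists. Their union $C''$, possibly empty, is also isotopic to a link of short geodesics. It suffices to show that each geodesic $\gamma$ of $C$ is one of these.

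Suppose it is not. Short geodesics have disjoint embedded tubes, whose radii $r$ satisfy $\cosh^2r\ge1/(A\cdot\text{length})$ [Me]. So $\gamma$ has a tube missing $C''$ whose meridian disk has area $a\ge n/(AY^{3/2})$. The area form of the meridian disks, divided by $a$ and smoothed, is a closed 2-form dual to $\gamma$. It is supported in the tube and has norm at most $2/a$.

Construct a surface $F_1$ from $D'$ as in §1, but untwisting only the long twists. The resulting diagram has at most $AY^3$ crossings, so $|\chi(F_1)|\le AY^3$. Map $F_1$, and the pants $P_k$ of the long twists, into $M$. Send their boundary curves on $K$ out to the cusp, and homotope the others onto $C''$. Each surface then has an integer intersection number with $\gamma$.

Triangulate each surface with at most $AY^3$ triangles, with vertices at the cusp or on $C''$, and straighten them. Each triangle has area at most $\pi$. So each intersection number has absolute value at most $AY^3/a$. For $A_2$ large this is less than 1, and all of them vanish.

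But $[F_1]+\sum2n_k[P_k]$, summed over the long twists, is the class of a Seifert surface for $K$. Its intersection number with $\gamma$ is 2, a contradiction. ∎

## §5. Drawing two grids

In a drawing of a weighted graph $G$ in the sphere, charge each crossing the product of the weights of its two edges. Let $\mathrm{cr}(G)$ be the least total cost. The construction below is a variant of the reduction of Cabello and Mohar [CM]. We give it in full because we need to know the optimal drawings.

Let $\varphi$ be a formula in conjunctive normal form, with variables $x_1,\dots,x_r$ and $m$ clauses. Let $u(\varphi)$ be the least number of clauses left false by an assignment. In a square, draw the following *lines*, each joining two opposite sides. Their endpoints are called *anchors*.

- The blue verticals, from left to right, are $s_0,d_1,s_1,\dots,d_r,s_r$. The *column* of the literal $x_i$ lies between $s_{i-1}$ and $d_i$. The column of $\neg x_i$ lies between $d_i$ and $s_i$.
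- The blue horizontals, from top to bottom, are $b_0,b_1,b_1',\dots,b_m,b_m'$. The *band* is the region between $b_0$ and $b_m'$.
- The red verticals $u_i,u_i'$ start at the top of the column of $x_i$, and end at the bottom of the column of $\neg x_i$.
- The red horizontal $h_0$ lies just below $b_0$. For $1\le j\le m$, the red horizontal $h_j$ starts on the left just above $b_j$, and ends on the right just below it.

The lines of each color form a grid. The vertices of $G$ include the anchors and the points where two lines of the same color meet. Call the edge of $h_j$ between $u_i$ and $u_i'$ a *rung*. To complete $G$, add a *wheel*: the boundary of the square, together with an outside vertex joined to every anchor.

Let $q$ be the number of pairs of a red and a blue line whose anchors alternate around the square. Put
$$W=10q^2,\qquad k_0=qW^2+3qW\,r(m+1).$$
The edges of the wheel have weight $k_0+1$. All other edges have weight $W$, with these exceptions:

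- the edges of the $d_i$ inside the band, and the rungs of $h_0$, have weight $W+3q$;
- the rungs of $h_1,\dots,h_m$ have weight $W-1$;
- in the column of each literal of clause $j$, the edge of $b_j$ has weight $W-1$ and that of $b_j'$ has weight $W+1$.

An assignment determines a *standard drawing*, with exactly $q$ crossings. Run $u_i,u_i'$ through the band in the column of whichever of $x_i,\neg x_i$ is true. Let $h_j$ cross $b_j$ along a rung, in the column of a true literal of clause $j$ if there is one. If the assignment leaves $u$ clauses false, the cost is
$$k_0-m(2W-1)+(W-1)u\le k_0.\tag{5}$$
Any two standard drawings differ by an isotopy of the red grid which fixes the boundary of the square.

**Lemma 5.** *The number $\mathrm{cr}(G)$ is given by (5), with $u=u(\varphi)$.*

*Proof.* Consider any drawing of cost at most $k_0$. The wheel is uncrossed. Each grid is connected away from its anchors, so it lies in the face of the wheel bounded by the rim. The $q$ alternating pairs must therefore cross. Since $(q+1)(W-1)^2>k_0$, each such pair crosses exactly once and there are no other crossings. So the blue grid is embedded, and has its columns and band.

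Every $h_j$ stays in the band, and crosses each $d_i$ on an edge of weight $W+3q$. This accounts for $r(m+1)$ occurrences of such an edge in a crossing. With one more occurrence, the cost would be at least
$$qW^2+W\bigl(3q\,r(m+1)+3q-2q\bigr)-3q^2>k_0.$$
So $u_i$ and $u_i'$ cross $d_i$ outside the band, and the rungs of $h_0$ are uncrossed. It follows that $u_i$ and $u_i'$ pass through the band in a single column. Declare the literal of that column true.

Each rung stays in its column, since $h_j$ crosses each blue vertical only once. The crossings of a red vertical with $b_j$ and $b_j'$ together cost $2W^2$. So the cost agrees with that of the standard drawing, except perhaps where $h_j$ crosses $b_j$. That crossing costs at least $(W-1)^2$, and at least $W(W-1)$ if clause $j$ is false. ∎

## §6. Building the knot and counting its crossings

Replace each edge of $G$ of weight $w$ by $w$ parallel edges. Then replace each vertex by a *web* of $10k_0$ concentric cycles, with the incident edges continued radially to the innermost cycle. Finally divide every edge into four.

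The result is a simple bipartite graph $H$, with $v$ vertices and $e$ edges. Before subdivision it is 2-connected. So $H$ remains connected when one vertex, or two adjacent vertices, are deleted. A standard drawing of $G$ of cost $y$ gives a drawing of $H$ with $y$ crossings. Let red pass over blue at each of them.

Surround each vertex $\alpha$ of $H$ by a *ring* $L_\alpha$, the boundary of a thin disk around $\alpha$ and its half-edges. Orient the rings clockwise or counterclockwise according to the bipartition. At the midpoint of each edge, two rings run side by side in the same direction. Insert there a twist with $t$ crossings, where $t$ is even. This gives a link $L$ in which adjacent rings have linking number $t/2$.

Now choose a spanning tree of $H$, and add one crossing to the twist on each of its edges. This joins the rings into a knot $K$, with a diagram $D$ having
$$c(D)=te+(v-1)+4y.\tag{6}$$
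The red part lies above the blue part, so an isotopy of the red grid lifts to an isotopy of the knot. Hence *$K$ does not depend on which standard drawing we use*.

On the Seifert surface of $D$, each of our twists carries a negative definite lattice of rank at least $t-1$. These lattices are supported in disjoint balls, so they are orthogonal. Therefore $-\sigma(K)\ge2(t-1)e-c(D)$, and
$$c(D)\le-\sigma(K)+X,\qquad X=2(v+e+4k_0).\tag{7}$$
The number $X$ does not depend on $t$, and our $e$ twists make $D$ an $X$-twisted diagram. Fix an even $t$ of size $AX^{20}$, large enough for Lemma 4 and Theorem 2. The diagram $D$ can be built from $\varphi$ and an assignment in polynomial time.

**Lemma 6.** *The knot $K$ and the link formed by $K$ and our $e$ crossing circles are hyperbolic. The circles are distinct geodesics in $S^3\setminus K$.*

*Proof.* First we show that the exterior of $\Theta$, the union of $K$ and the crossing disks, is a handlebody. The twists can be pushed into neighborhoods of the crossing disks, so they do not affect this exterior. Filling in the disks bounded by the rings removes 1-handles from it, and leaves the exterior of the spatial graph $H$.

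Next fill in all faces, except the central one, of the planar subgraph coming from the wheel and its webs. This produces a disk. The red and blue parts lie in two further disks with the same boundary, one above and one below, and cut them into cells. Filling in those cells leaves three balls. So the exterior of $\Theta$ is obtained from balls by adding 1-handles.

Consequently no torus missing $\Theta$ is incompressible in $S^3\setminus K$. This gives condition (c) of Lemma 2.

A sphere as in (a) meets just one ring. Since $H$ has no cut vertex, all the other rings and all the crossing disks lie on one side. The arc on the other side is unknotted, or it would give an incompressible torus missing $\Theta$.

Condition (b) holds because different circles link different pairs of rings.

By Lemma 2, the JSJ tori lie in a handlebody, so there are none, and the link is hyperbolic. Now apply Lemma 4(1). ∎

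**Lemma 7.** *Let $L'$ be any link whose components are indexed by the vertices of $H$, with linking number $\pm t/2$ between adjacent ones. Then every diagram of $L'$ has at least $te+4\,\mathrm{cr}(G)$ crossings.*

*Proof.* At least $te$ crossings are between adjacent components. Call all the others *bad*, and suppose there are $x$ of them. We may assume $x<5k_0$, since $\mathrm{cr}(G)\le k_0$. Then each web has a concentric cycle none of whose components takes part in a bad crossing. For the web at a vertex $a$ of $G$, let $U_a$ be the union of the projections of the components on such a cycle. The sets $U_a$ are connected and pairwise disjoint.

Each parallel copy of an edge $ab$ of $G$ gives a path in $H$ between the chosen cycles. Call the union of the projections of its interior components a *chain*. A chain meets $U_a$ and $U_b$, and no other $U$. Different chains meet only at bad crossings.

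The union of a chain with $U_a$ and $U_b$ is a connected graph with all degrees even, so it has no bridge. By Menger's theorem, the chain contains two edge-disjoint arcs from $U_a$ to $U_b$. A crossing with another chain lies on at most one of them.

For each edge of $G$, independently choose one of its chains and one of the two arcs, uniformly at random. Collapse to a point a tree in each $U_a$ containing the ends of the chosen arcs. This gives a drawing of $G$.

A bad crossing between chains of edges of weights $w,w'$ survives with probability at most $1/(4ww')$, and then costs $ww'$. So the expected cost is at most $x/4$, and $x\ge4\,\mathrm{cr}(G)$. ∎

*Proof of Theorem 1.* We claim that
$$c(K)=te+(v-1)+4\,\mathrm{cr}(G).\tag{8}$$
The upper bound follows from (6) and Lemma 5.

For the lower bound, let $D'$ be a minimal diagram of $K$. It satisfies (7), since $c(D')\le c(D)$. By Lemma 6 and Theorem 2, after an isotopy our crossing circles $C_i$ are crossing circles of twists of $D'$. Delete one crossing from each of the $v-1$ twists of $D'$ that correspond to the spanning tree. We get a link $L'$ with a diagram of $c(D')-(v-1)$ crossings.

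To compare $L'$ with $L$, we must compare our disks $\Delta_i$ with the disks $\Delta_i'$ coming from $D'$. In the hyperbolic link complement, both systems of pants can be made totally geodesic [Ad]. Two distinct such pants could meet only in simple geodesics, and in a pair of pants these run out to the cusps. But on each cusp all our pants have parallel boundaries. So any two of them are equal or disjoint.

Suppose $\Delta_i'\ne\Delta_i$, and let $C_i$ belong to the edge $\alpha\beta$. The sphere $\Delta_i\cup\Delta_i'$, pushed slightly off $\Delta_i$, meets $L$ in four points. Each of $L_\alpha,L_\beta$ passes once through $\Delta_i$. By parity, all four points lie on these two rings.

Since $H\setminus\{\alpha,\beta\}$ is connected, all the other rings and disks lie on one side of the sphere. The ball on the other side meets $K$ in two arcs. Both run from $\Delta_i$ to $\Delta_i'$, because the two punctures of each disk have the same sign. These balls are disjoint for different $i$.

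Thus $L$ and $L'$ differ only in whether a half twist is removed at one end of such a ball or at the other. This choice changes neither how the four ends are connected nor the signed number of crossings between the two arcs. So $L'$ has the same linking numbers as $L$. Lemma 7 now gives $c(D')-(v-1)\ge te+4\,\mathrm{cr}(G)$, which proves (8).

By (8) and Lemma 5,
$$c(K)=c_0+4(W-1)\,u(\varphi),$$
where $c_0$ is computable in polynomial time. So $\varphi$ is satisfiable if and only if $c(K)\le c_0$. This proves the first statement.

For the second, take a formula $\psi$ and a new variable $x_0$. Form $\varphi$ by adding $x_0$ to every clause of $\psi$ and adding the clause $\neg x_0$. Then $\varphi$ is satisfiable exactly when $\psi$ is. Any assignment with $x_0$ true leaves exactly one clause false. The diagram built from such an assignment is therefore minimal if and only if $\psi$ is unsatisfiable. All of these knots are hyperbolic, by Lemma 6. ∎

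We have made no attempt to optimize the exponent in Theorem 2. We also do not know whether deciding $c(K)\le k$ lies in NP when $k$ is part of the input.

The corresponding question for canonical genus is not settled by this argument. The rows of crossings that occur in [Br] have oppositely oriented strands, so their circles have linking number zero with the knot. Both §3 and §4 depend on that linking number being positive. A version of Theorem 2 for such rows, again with a polynomial threshold, would be a natural step toward deciding whether canonical genus is NP-hard as well.
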